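# The uncertainty region of three correlated sources is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gohari, Yang and Jaggi gave a single-letter characterization of the uncertainty region of two correlated sources. We prove that two is the largest number of sources for which such a characterization exists. For three memoryless sources with a rational joint law, no algorithm can even approximate the region. The same method shows that a fixed lossless source network with two encoders has an uncomputable rate region, and that the Csiszár–Körner entropy characterization problem has no computable solution in general.

## 1. Introduction

Random variables take finitely many values, and logarithms are binary. For a source $(X_1,\dots,X_m)\sim p$, the *uncertainty region* $U(p)$ is the closure of the set of vectors

$$\Big(\tfrac1nH(K\mid X_J^n)\Big)_{J\subseteq[m]},$$

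taken over all $n$ and all $K$ jointly distributed with $n$ i.i.d. copies of the source. It is convex by time sharing.

### Previously known results

Gohari, Yang and Jaggi [1, Theorem 1] determined $U(p)$ for $m=2$, using one auxiliary variable of bounded cardinality. Li and El Gamal [2] described the corresponding mutual information region through the Gray–Wyner region. The related entropy characterization problem is solved for one source and two channels [3], [4, Ch. 15]. To my knowledge, the case $m\ge3$ and the general entropy characterization problem have remained open.

Earlier impossibility results are of two kinds.

- Exact questions about network coding and entropic or almost entropic vectors are undecidable [5, 6, 7]. There the number of variables grows with the instance, and approximation is not ruled out.
- Capacities of channels *with memory* are uncomputable [8]. Agarwal [9] used this to exclude finite-letter formulas for them.

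### New results

**Theorem 1.** There is an algorithm that, given a Turing machine $M$, outputs a rational law $p$ of three random variables and a vector $u\in\mathbb Q^8$ such that $u\in U(p)$ if and only if $M$ halts.

**Corollary 2.** Fix the number $m$ of sources, and consider rational $p$ and $u$.

1. An algorithm computing $\operatorname{dist}(u,U(p))$ to any requested accuracy exists if and only if $m\le2$.
2. For $m\ge3$, the pairs $(p,u)$ with $u\notin U(p)$ are not recursively enumerable. Thus no sound, mechanically checkable system of converse proofs is complete.
3. For $m\ge3$, $U(p)$ has no finite-letter characterization.

A *finite-letter characterization* states that $u\in U(p)$ exactly when there exist auxiliary variables, jointly distributed with finitely many copies of the source, that satisfy a finite and/or combination of non-strict rational linear inequalities in $u$ and the joint entropies. The formula, the number of copies and the cardinality bounds may depend computably on $p$.

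For the second theorem, consider a memoryless source $(W,Y_1,Y_2,Y_3,Z)$ and the following fixed network.

- Encoder 0 sees $W^n$ and sends one message $K$, at rate $R_0$, to four decoders.
- Decoder $j\in\{1,2,3\}$ has side information $Y_j^n$ and wants $W^n$.
- Decoder 4 wants $Z^n$. It also receives a message of rate $R_1$ from an encoder that sees $Z^n$.

Achievability has its usual meaning, with vanishing block error probability.

**Theorem 3.** From $M$ one can compute a rational source and a rational pair $(R_0,R_1)$ that is achievable in this network if and only if $M$ halts.

In both theorems the alphabets depend on $M$.

The proof starts from the undecidability theorem behind the refutation of the Aldous–Lyons conjecture [10, 11], which concerns permutations of finite sets. The main new tool is a rigidity theorem: three entropy conditions force $K$ to act like a permutation of the source bits.

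**Conventions.** Asymptotic notation refers to a sequence of instances, and $o(n)$ denotes a quantity whose ratio to $n$ tends to zero. We repeatedly use the following consequence of Fano's inequality.

> **(F)** If two strings of length $O(n)$ over a fixed alphabet differ in $o(n)$ positions in expectation, then each has conditional entropy $o(n)$ given the other.

## 2. Entropy conditions that force a permutation

Consider a sequence of triples $(K,A,B)$ with $A,B\in\mathbb F_2^N$. Let $S,T\subseteq[N]$ contain each index independently, with probabilities $a$ and $b$ respectively, independently of $(K,A,B)$. Put

$$f(a,b)=\tfrac1N H(A_S,B_T\mid K,S,T).$$

**Theorem 4 (rigidity).** Fix $0<\alpha<a_0\le1$. Suppose that

$$f(a_0,0)\to a_0,\qquad f(0,1)\to1,\qquad \limsup f(\alpha,\alpha)\le2\alpha-\alpha^2 .$$

Then, for suitable densities $a,b\to0$, the variable $K'=(K,S,T,A_S,B_T)$ determines a permutation matrix $\Pi$ and a vector $c$ with

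$$H(B\mid K')=N-o(N),\qquad \mathbb E\,d_{\rm Ham}(A,\Pi B+c)=o(N).$$

Conditioning on a few random coordinates is the "pinning" device of Montanari [13] and Raghavendra and Tan [14].

*Proof.* Write the bits as signs $\pm1$. Under the conditional law given $K'$, define:

- $h_i$ and $h'_j$, the entropies of $A_i$ and $B_j$;
- $I_{ij}$ and $R_{ij}$, the mutual information and covariance of $A_i$ and $B_j$;
- $\Sigma$ and $\Sigma'$, the covariance matrices of $A$ and $B$.

Differentiating the polynomial $f$ gives

$$\mathbb E\sum_i h_i=N(1-a)f_a,\qquad \mathbb E\sum_{i,j}I_{ij}=-N(1-a)(1-b)f_{ab},$$

$$\sum_{i\ne i'}I(A_i;A_{i'}\mid K')=-N(1-a)^2f_{aa},$$

and the symmetric identities for $B$. In each variable, $f$ is nondecreasing, concave and 1-Lipschitz.

**Step 1: the limit of $f$.** Let $g$ be a uniform subsequential limit of $f-(a+b-ab)$ on $[0,a_0]\times[0,1]$. It is concave in each variable and nonnegative at the four corners, so $g\ge0$. The last hypothesis gives $g(\alpha,\alpha)=0$.

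A nonnegative concave function on an interval that vanishes at an interior point is identically zero. Applying this in each variable gives $g=0$. Hence $f\to a+b-ab$ on the rectangle. By concavity, $f_a\to1-b$ and $f_b\to1-a$ in its interior.

**Step 2: covariance bounds.** Fix $0<\delta\le1/100$. We will choose $\gamma\le\delta$ with $0<2\gamma<a_0$ in Step 5. Expectations now include an average over $(a,b)$ uniform in $[\gamma,2\gamma]^2$. Integrating the identities above and using Step 1 gives

$$\mathbb E\sum_i(1-h_i)\le(4\gamma+o(1))N,\qquad \mathbb E\sum_{i,j}I_{ij}\ge(1-4\gamma-o(1))N. \tag{1}$$

The first bound also holds at each fixed point of the square. The average of $f_{aa}$ tends to zero, so Pinsker's inequality gives

$$\mathbb E\sum_{i\ne i'}\Sigma_{ii'}^2=o(N). \tag{2}$$

The same bounds hold for $h'$ and $\Sigma'$.

For centred random vectors $(U,V)$ with an independent copy $(U',V')$, Cauchy–Schwarz gives

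$$\|\operatorname{Cov}(U,V)\|_F^2=\mathbb E[\langle U,U'\rangle\langle V,V'\rangle]\le\|\operatorname{Cov}U\|_F\,\|\operatorname{Cov}V\|_F .$$

Apply this conditionally on $K'$, and then use Cauchy–Schwarz and (2). For any index set $\mathcal E$ determined by $a,b,K'$ with $\mathbb E|\mathcal E|\le(s+o(1))N$, we get

$$\mathbb E\sum_{i\in\mathcal E}\sum_jR_{ij}^2\le(\sqrt s+o(1))N. \tag{3}$$

The same holds for sets of columns. In particular, $\mathbb E\sum_{i,j} R_{ij}^2\le(1+o(1))N$.

**Step 3: nearly determined bits.** Let $\psi(h)=\min(h,\delta)$, and let $\Psi(a,b)$ be the expectation of $\sum_i\psi(h_i)$ at fixed $(a,b)$.

Revealing $B_j$ lowers $h_i$ by $I_{ij}$ on average. By Jensen's inequality, it lowers $\psi(h_i)$ by at least $I_{ij}\mathbf 1[h_i\le\delta]$ on average. So $-\Psi_b$ is at least the expectation of $\sum_{i,j}I_{ij}\mathbf 1[h_i\le\delta]$ at $(a,b)$.

Since $\delta h\le\psi(h)\le\delta$ on $[0,1]$, the first bound in (1) gives

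$$\Psi(a,\gamma)-\Psi(a,2\gamma)\le(4\gamma\delta+o(1))N.$$

Averaging over the square, and arguing symmetrically for $B$, we obtain

$$\mathbb E\sum_{i,j}I_{ij}\mathbf 1[\min(h_i,h'_j)\le\delta]\le(8\delta+o(1))N. \tag{4}$$

**Step 4: an inequality for two bits.** Two signs with marginals $p_1,p_2$ and covariance $r$ have joint law $p_1(x)p_2(y)+xyr/4$. Their mutual information is

$$I=\frac1{\ln2}\sum_{x,y}p_1(x)p_2(y)\,\varphi\Big(\frac{xyr}{4p_1(x)p_2(y)}\Big),\qquad \varphi(t)=(1+t)\ln(1+t)-t.$$

The function $\varphi(t)/t^2$ extends continuously to $[-1,\infty)$. So $I/r^2$ extends continuously to the compact set of laws in which both entropies are at least $\delta$.

For unbiased signs,

$$I=\sum_{k\ge1}\frac{r^{2k}}{2k(2k-1)\ln2}\le\tfrac34r^2+\tfrac14r^4,$$

because the coefficients sum to 1 and the first is less than $3/4$. By uniform continuity there are $C$ and $\theta\in(0,1/2)$, depending only on $\delta$, such that

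$$I\le Cr^2\quad\text{if both entropies are at least }\delta, \tag{5}$$

$$I\le(\tfrac34+\delta)r^2+\tfrac14r^4\quad\text{if both entropies are at least }1-\theta. \tag{6}$$

**Step 5: the matching.** Choose $\gamma$ so that also $C\sqrt{4\gamma/\theta}\le\delta$. Call a row $i$ *exceptional* if $h_i<1-\theta$, or if $|\Sigma_{ii'}|\ge1/2$ for some $i'\ne i$. Define exceptional columns in the same way. By (1) and (2), the expected number of each is at most $(4\gamma/\theta+o(1))N$.

By (3), (4) and (5), pairs with an exceptional index contribute at most $(10\delta+o(1))N$ to $\mathbb E\sum I_{ij}$. Write $\sum'$ for the sum over the remaining pairs. Then (1), (3) and (6) give

$$(1-14\delta-o(1))N\le(\tfrac34+\delta)N+\tfrac14\mathbb E{\sum}'R_{ij}^4 .$$

Therefore

$$\mathbb E{\sum}'R_{ij}^4\ge(1-60\delta-o(1))N,\qquad \mathbb E{\sum}'R_{ij}^2(1-R_{ij}^2)\le(60\delta+o(1))N .$$

Put $\zeta=\sqrt\delta$, and call a remaining pair *tight* if $R_{ij}^2\ge1-\zeta$. By the second bound, pairs that are not tight contribute at most $(60\zeta+o(1))N$ to the first sum. So the expected number of tight pairs is at least $(1-120\zeta-o(1))N$.

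In a tight pair, both conditional means have square at most $\zeta$. Hence $A_i=\pm B_j$, with a sign determined by $K'$, except with conditional probability at most $\zeta$.

If $(i,j)$ and $(i',j)$ were both tight with $i\neq i'$, then $|\Sigma_{ii'}|\ge1-5\zeta\ge1/2$, and $i$ would be exceptional. The symmetric argument applies to two tight pairs in one row. So the tight pairs form a matching.

Extend this matching to a signed permutation. The expected number of mismatched bits is at most $(121\zeta+o(1))N$. Fix $(a,b)$ attaining at most this average. We also have $H(B\mid K')\ge H(B\mid K)-4\gamma N$. Letting $\delta\to0$ sufficiently slowly along the sequence completes the proof. ∎

Now suppose that $N=nD$ with $D$ fixed, and view $A$ and $B$ as strings of $n$ letters from $\mathbb F_2^D$. A *linear channel* draws a noise variable from a fixed finite law. It outputs the noise together with a noise-dependent linear function of the two input letters, called the *data*.

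For a permutation matrix $\Pi$, let $\mathcal N_\Pi$ be the random space of vectors $b$ such that $n$ independent channel uses give zero data on the input $(\Pi b,b)$. Put

$$\Phi(\Pi)=\tfrac1n\mathbb E\dim\mathcal N_\Pi .$$

**Corollary 5.** Assume the hypotheses of Theorem 4. Let $O$ be the output of a fixed linear channel on $(A,B)$, with noise independent of $(K,A,B)$. Then

$$H(B\mid K,O)\ge n\min_\Pi\Phi(\Pi)-o(n).$$

*Proof.* Choose $S,T$ independently of the noise. Let $O'$ be the output on $(\Pi B+c,B)$ with the same noise. By (F),

$$H(B\mid K,O)\ge H(B\mid K',O')-o(n).$$

Given $K'$ and the noise, $O'$ is an affine function of $B$ of rank $N-\dim\mathcal N_\Pi$. So

$$H(B\mid K',O')\ge H(B\mid K')-N+n\,\mathbb E\Phi(\Pi).$$

Since $H(B\mid K')=N-o(N)$, the claim follows. ∎

## 3. From Turing machines to permutations of bits

We use the following theorem of Bowen, Chapman, Lubotzky and Vidick [10, Theorems 1.13 and 7.3] and Bowen, Chapman and Vidick [11, Theorem 1.1]. See also the summary in [12, §2].

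**Theorem A.** From a Turing machine $M$ one can compute a finite set $\Gamma$, a finite nonempty subset $F$ of the free group on $\Gamma$, a family $\mathcal D\subseteq2^F$, and a rational $\lambda\in(0,1]$ with the following properties. Say that a point $x$ of an action *passes* if $\{g\in F:gx=x\}\in\mathcal D$.

- If $M$ halts, there is an action on a nonempty finite set in which every point passes.
- Otherwise, in every finite action at least a $\lambda$ fraction of the points fail.

The cited papers use a distribution on finitely many challenges. Taking their conjunction gives the form above.

### Port graphs

Let $r\ge1$ bound the lengths of the words in $F$. Put

$$q=2|F|+1,\qquad P=\Gamma\sqcup\mathbb Z_q,\qquad \mu=|F|(2r+1)+2 .$$

A *port graph* is a finite bipartite multigraph in which each edge has a left port and a right port in $P$, and no port is used twice at a vertex. It is *full* if every vertex uses every port.

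For $s\in\Gamma$, an *$s$-edge* is an edge with ports $(s,s)$. A *name edge* has ports $(0,j)$ with $j\in\mathbb Z_q$. It gives its left endpoint $x$ the *name* $\nu(x)=j$.

For left vertices, write $x\xrightarrow{s}y$ and $y\xrightarrow{s^{-1}}x$ if the $s$-edge at $x$ and the name edge at $y$ have the same right endpoint. Compose these relations along the reduced word $g$, read from right to left, to define $x\xrightarrow{g}y$.

A *fault* is any of the following:

- **(F1)** an edge with two different ports, at least one of them in $\Gamma$;
- **(F2)** two name edges with the same right endpoint;
- **(F3)** distinct vertices $x,y$ with the same name and $x\xrightarrow{g}y$ for some $g\in F$;
- **(F4)** named vertices $x$ and $(y_g)_{g\in F}$ with $x\xrightarrow{g}y_g$ and $\{g:\nu(y_g)=\nu(x)\}\notin\mathcal D$.

Every fault is witnessed by a connected subgraph with at most $\mu$ edges. Let $\mathcal G$ be the finite, computable list of connected faulty port graphs with at most $\mu$ edges, up to isomorphism.

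A *covering* is a graph map that preserves sides and ports, under which each vertex uses exactly the same ports as its image. Any nonempty cover of a connected faulty graph is faulty. Indeed, edges and walks lift, names are preserved, and vertices above distinct vertices are distinct.

**Lemma 6.** If $M$ halts, there is a nonempty, full, fault-free port graph. Otherwise, every fault-free port graph with $n$ vertices on each side has at least $\lambda n/\mu$ unused left ports.

*Proof.* Suppose that $M$ halts, and take an action in which every point passes. The graph joining $x$ to $gx\ne x$, for $g\in F$, has degree at most $2|F|$. So it has a proper colouring $\nu$ by $\mathbb Z_q$.

Take a left and a right copy of the set. Join left $x$ to right $sx$ with ports $(s,s)$, for each $s\in\Gamma$. Join left $x$ to right $x$ with ports $(j,j+\nu(x))$, for each $j\in\mathbb Z_q$. This graph is full and has no fault (F1) or (F2). Since $x\xrightarrow{g}y$ means $y=gx$, it has no fault (F3) or (F4).

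Now suppose that $M$ does not halt, and take a fault-free graph with $tn$ unused left ports. Since (F1) and (F2) are absent, at least $(1-t)n$ right vertices have an $s$-edge, and at least $(1-t)n$ have a name edge. Hence $\xrightarrow{s}$ is a partial injection defined on at least $(1-2t)n$ points. Extend it to a permutation, for each $s$.

For all but at most $\mu tn$ points $x$, the point $x$ and all the points $gx$ are named, and $x\xrightarrow{g}gx$, for every $g\in F$. Such a point passes, because (F3) and (F4) are absent. Thus $\mu t\ge\lambda$. ∎

### Wirings

Give the edges of the disjoint union of $\mathcal G$ distinct integer labels $\omega(e)\in\{3,\dots,k\}$. Put $d=k|P|$, and view a vector in $\mathbb F_2^d$ as having $k$ bits in each port.

Let $x$ be a vertex of this union. A vector has *type $x$* if it has Hamming weight $\omega(e)$ in the port used by each edge $e$ at $x$, and weight zero in the other ports. Define two sets of vectors:

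- $\mathcal V$ consists of all vectors whose type is a left vertex, and all weight-two vectors supported in a single port.
- $\mathcal W$ consists of all vectors whose type is a right vertex, and all vectors with weight at most one in every port.

Note that $0\notin\mathcal V$ and $0\in\mathcal W$.

Fix $L\ge0$ and put $D=(L+1)d$. Take $n$ left sites and $n$ right sites. Each site has blocks $0,\dots,L$ of $d$ bits, and block 0 is called *main*.

A *wiring* $\Pi$ is a perfect matching between the $nD$ left bits and the $nD$ right bits. We identify it with a permutation matrix. It is *standard* if each non-main left bit is wired to the right bit with the same index.

An *obstruction* is a nonempty set of wires such that:

- all its left ends are main;
- at each left site, the indicator vector of its ends lies in $\mathcal V\cup\{0\}$;
- at each right site, the indicator vector of its main ends lies in $\mathcal W$.

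**Lemma 7.** If $M$ halts, some standard wiring has no obstruction. Otherwise, every wiring has at least $\lambda n/\mu^2$ pairwise disjoint obstructions, each with at most $k\mu$ wires.

*Proof.* Suppose that $M$ halts. Replace each edge of the full fault-free graph by $k$ parallel wires between main blocks, and complete this to a standard wiring.

Suppose there is an obstruction. Give each edge a weight equal to the number of its wires in the obstruction. Weight one is impossible at the left end, and weight two is impossible at the right end. So every touched vertex has a type, which is unique because the labels are distinct.

Map each touched vertex to its type, and each edge of weight $\omega(e)$ to $e$. This makes each component of the touched subgraph a cover of a member of $\mathcal G$. The graph therefore has a fault, a contradiction.

Now suppose that $M$ does not halt. Call a main left port *intact* if its $k$ wires all end in one main port of one right site. A port that is not intact has two wires whose right ends do not lie in a common main port. These two wires form an obstruction. Let $t_1$ be the number of such ports.

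The intact ports define a port graph. Take a maximal family of edge-disjoint copies of members of $\mathcal G$ in it, say $t_2$ copies. Each copy gives an obstruction, by choosing $\omega(e)$ wires along each edge $e$. All $t_1+t_2$ obstructions are disjoint.

Deleting the edges of the copies leaves a fault-free graph. Lemma 6 gives $t_1+\mu t_2\ge\lambda n/\mu$, so $t_1+t_2\ge\lambda n/\mu^2$. ∎

## 4. The three sources and the halting case

Set

$$\varepsilon=\frac{4^{-d}}{2d},\qquad \eta=(\varepsilon/2)^d,\qquad \kappa=(\eta\varepsilon^24^{-d})^{k\mu},\qquad \xi=\frac{\kappa\lambda}{2\mu^2}.$$

These numbers do not depend on $L$. Choose $L$ so that

$$d\big(1-\eta(1-\varepsilon)^d\big)^L\le\xi. \tag{7}$$

For each $v\in\mathbb F_2^d$, fix a linear map $Q_v:\mathbb F_2^d\to\mathbb F_2^d$ with kernel $\{0,v\}$, taking $Q_0$ to be the identity. Draw the following independently:

- $A=(A_0,\dots,A_L)$ and $B=(B_0,\dots,B_L)$, each uniform in $\mathbb F_2^D$;
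- $v_0,\dots,v_L$, each zero with probability $1-\eta$ and otherwise uniform in $\mathcal V$;
- $w$, uniform in $\mathcal W$;
- a pattern $\tau$ that erases each of $2D$ bits independently with probability $\varepsilon$.

Put $\sigma=(v_0,\dots,v_L,w)$ and

$$C_0=Q_{v_0}A_0,\qquad C_\ell=A_\ell+\mathbf 1[v_\ell\ne0]\,Q_wB_0\quad(1\le\ell\le L).$$

The three sources are

$$X=(\sigma,C_0,\dots,C_L),\qquad Y=B,\qquad Z=(\tau,\ \text{the unerased bits of }(A,B)).$$

Their law $p$ is rational and computable from $M$. The non-main blocks act as one-time pads: they let the pair $(X,Z)$ see $Q_wB_0$, while $X$ alone does not.

Boldface denotes strings of $n$ letters, and $N=nD$. In this section and the next, $\Phi$ refers to the linear channel $(A,B)\mapsto(X,Z)$.

**Lemma 8.**

1. If $M$ does not halt, every wiring has $\Phi\ge2\xi$.
2. Some standard wiring has $\Phi\ge\xi$.
3. If $M$ halts, some standard wiring has $\Phi\le\xi$.

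*Proof.* Take an obstruction with at most $k\mu$ wires. The indicator of its right ends lies in $\mathcal N_\Pi$ whenever the following events all occur:

- at each touched left site, $v_0$ equals the indicator vector of its ends;
- at each touched right site, $w$ equals the indicator vector of its main ends;
- all its ends are erased.

This has probability at least $\kappa$. Disjoint obstructions give linearly independent vectors, so Lemma 7 proves part 1.

For part 2, take a standard wiring with $n=1$ that has a port that is not intact. It has a two-wire obstruction, so $\Phi\ge\kappa\ge\xi$.

For part 3, take the standard wiring with no obstruction. Call $i\in[n]$ *good* if, for some $\ell\ge1$, we have $v_{i,\ell}\ne0$ and no bit of $A_{i,\ell}$ is erased. If $b\in\mathcal N_\Pi$ and $i$ is good, then $Q_{w_i}b_{i,0}=0$.

Suppose that $b\in\mathcal N_\Pi$ also has $b_{i,0}=0$ at every index that is not good. Then $b_{i,0}\in\{0,w_i\}$ for all $i$. Put $a=\Pi b$. The equations $C_\ell=0$ give $a_{i,\ell}=0$ for $\ell\ge1$, and $a_{i,0}\in\{0,v_{i,0}\}$. The wires in the support of $b$ would therefore form an obstruction unless $b=0$.

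Hence $\dim\mathcal N_\Pi$ is at most $d$ times the number of indices that are not good. Now apply (7). ∎

For a standard wiring, consider $K_\Pi=\mathbf A+\Pi\mathbf B$. We compute its uncertainty vector from four observations.

- $K_\Pi$ is uniform and independent of $\mathbf B$. Given $\mathbf B$, it is equivalent to $\mathbf A$.
- $K_\Pi$ is independent of $\mathbf X$. Indeed, given $K_\Pi$ and $\boldsymbol\sigma$, the string $\mathbf A$ is uniform, and the main blocks of $\mathbf B$ are functions of the main blocks of $\mathbf A$. So the blocks $C_{i,\ell}$ are independent and uniform on their ranges.
- Given $\mathbf Z$, a bit of $K_\Pi$ is known if both ends of its wire are unerased. The other bits are jointly uniform.
- $H(\mathbf A,\mathbf B\mid K_\Pi,\mathbf X,\mathbf Z)=n\Phi(\Pi)$.

So the uncertainty vector of $K_\Pi$ is $u(\Phi(\Pi))$, where $u(t)$ has coordinates

$$u_\emptyset=u_X=u_Y=D,\qquad u_Z=D\big(1-(1-\varepsilon)^2\big),\qquad u_{XZ}=H(A,B\mid X,Z)-t,$$

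$$u_{XY}=H(A\mid X,Y),\qquad u_{YZ}=H(A\mid Y,Z),\qquad u_{XYZ}=H(A\mid X,Y,Z).$$

Each entropy here is the expected dimension of a kernel, so it is a computable rational number.

**The vector in Theorem 1 is $u=u(\xi)$.** If $M$ halts, parts 2 and 3 of Lemma 8 and convexity give $u\in U(p)$.

## 5. The non-halting case

Suppose that $M$ does not halt and that $u(\xi)\in U(p)$. Take a sequence of variables $K$ whose uncertainty vectors tend to $u(\xi)$.

For every subfamily $\mathbf J$ of the three source strings,

$$H(\mathbf J\mid K)=H(\mathbf J)+H(K\mid\mathbf J)-H(K).$$

Comparing with the variables $K_\Pi$ therefore gives

$$H(\mathbf B\mid K)=N+o(n),\qquad H(\mathbf X\mid K)=H(\boldsymbol\sigma)+N-\eta n+o(n), \tag{8}$$

$$H(\mathbf Z\mid K)=H(\boldsymbol\tau)+(1-\varepsilon^2)N+o(n), \tag{9}$$

$$H(\mathbf B\mid K,\mathbf X,\mathbf Z)=\xi n+o(n), \tag{10}$$

$$I(\mathbf X;\mathbf Z\mid\mathbf B,K)=o(n),\qquad H(\mathbf X,\mathbf Z\mid\mathbf B,K)=H(\boldsymbol\sigma,\boldsymbol\tau)+o(n). \tag{11}$$

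We cannot yet apply Corollary 5, because $K$ may depend on the noise. We use (11) and the next lemma to remove this dependence.

**Lemma 9.** Let $p_1,p_2$ be positive laws on two finite sets. Suppose that each element carries a subspace of $\mathbb F_2^d$, and that under each law this subspace is nonzero with probability less than $4^{-d}$.

An *observation* is an element together with a coset of its subspace. Let $\rho$ be a law on pairs of observations, one from each set, whose cosets intersect. Put

$$\Lambda(\rho)=H(\rho)+\mathbb E_\rho\log(p_1p_2),\qquad \operatorname{err}(\rho)=\min_{a\in\mathbb F_2^d}\rho\{a\text{ is not in both cosets}\},$$

where $p_1,p_2$ are evaluated at the observed elements. If $\rho$ is a product law, then $\Lambda(\rho)\le0$, and equality implies $\operatorname{err}(\rho)=0$.

*Proof.* Let $m_j$ be the sum of $p_j$ over the observations in the support of the $j$-th marginal. Then $m_j\le2^d$, and Jensen's inequality gives $\Lambda\le\log(m_1m_2)$.

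If one support contains no singleton coset, its mass is less than $2^d4^{-d}$, so $\Lambda<0$.

Otherwise both supports contain a singleton coset. Every coset in one support meets every coset in the other. So these singletons are the same point, and it lies in all the cosets. Then $m_1,m_2\le1$ and $\operatorname{err}(\rho)=0$. ∎

**Step 1: a substitute for $\mathbf A$.** For each block index $j=(i,\ell)$, define two observations of $A_{i,\ell}$.

- $O_j$ consists of $v_{i,\ell}$ and a coset. The coset is $A_{i,0}+\{0,v_{i,0}\}$ if $\ell=0$, and $\{A_{i,\ell}\}$ otherwise.
- $O'_j$ consists of the erasure pattern of $A_{i,\ell}$ and the coset specified by its unerased bits.

Lemma 9 applies, because $\eta<4^{-d}$ and $d\varepsilon<4^{-d}$. Given $\mathbf B$, the string $\mathbf X$ is equivalent to $(\mathbf O,\mathbf w)$, and $\mathbf Z$ is equivalent to $\mathbf O'$ together with the erasure pattern of $\mathbf B$. So (11) implies

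$$I(\mathbf O;\mathbf O'\mid\mathbf B,K)\le\delta^2n,\qquad H(\mathbf O,\mathbf O'\mid\mathbf B,K)\ge n(L+1)\big(H(p_1)+H(p_2)\big)-o(n),$$

for some positive $\delta\to0$.

We use the wringing argument of Dueck [15]. While some $j$ has $I(O_j;O'_j\mid\mathbf B,K)>\delta$, append $(O_j,O'_j)$ to $K$. By the chain rule, each step lowers $I(\mathbf O;\mathbf O'\mid\mathbf B,K)$ by more than $\delta$. So there are at most $\delta n$ steps, and all the preceding estimates persist.

Choose $j$ uniformly, and let $\rho$ be the random conditional law of $(O_j,O'_j)$ given $(\mathbf B,K)$. Its expected mutual information tends to zero. By subadditivity of entropy, $\mathbb E\Lambda(\rho)\ge-o(1)$.

The pair $(\ell,\rho)$ ranges over a fixed compact space, on which mutual information, $\Lambda$ and $\operatorname{err}$ are continuous. Every subsequential weak limit is therefore supported on product laws and has $\mathbb E\Lambda\ge0$. By Lemma 9, it is supported where $\operatorname{err}=0$. Hence $\mathbb E\operatorname{err}(\rho)\to0$.

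Choosing a minimizing point in each block defines a function $\hat{\mathbf A}$ of $(\mathbf B,K)$. The outputs computed from $(\hat{\mathbf A},\mathbf B,\boldsymbol\sigma,\boldsymbol\tau)$ agree with $(\mathbf X,\mathbf Z)$ at all but $o(n)$ letters in expectation.

**Step 2: independent noise.** By (F),

$$H(\mathbf X,\mathbf Z\mid\mathbf B,K,\boldsymbol\sigma,\boldsymbol\tau)=o(n).$$

Together with (11), this gives $I(\boldsymbol\sigma,\boldsymbol\tau;\mathbf B,K)=o(n)$.

Marton's inequality [16] states that a law on $n$ letters at relative entropy $\Delta$ from a product law can be coupled to that product law with expected Hamming distance at most $\sqrt{n\Delta}$. Apply it conditionally on $(\mathbf B,K)$, and average using Jensen's inequality. We obtain new noise that has the correct i.i.d. law, is exactly independent of $(\mathbf B,K)$, and differs from the old noise at $o(n)$ letters in expectation.

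Replace $\mathbf A$ by $\hat{\mathbf A}$, replace the noise by the new noise, and recompute $\mathbf X$ and $\mathbf Z$. By (F), equations (8), (9) and (10) still hold. The noise is now independent of $(K,\mathbf A,\mathbf B)$.

**Step 3: rigidity.** We check the hypotheses of Theorem 4 for the new triple, with $\alpha=1-\varepsilon$ and $a_0=1-\varepsilon/2$. Equations (8) and (9) give

$$f(0,1)\to1,\qquad f(\alpha,\alpha)\to1-\varepsilon^2=2\alpha-\alpha^2 .$$

A random set $S$ of density $a_0$ misses a given block entirely with probability $(\varepsilon/2)^d=\eta$. We can therefore couple $S$ with $\boldsymbol\sigma$, independently of $(K,\mathbf A,\mathbf B)$, so that $S$ misses exactly the blocks with $v_{i,\ell}\ne0$.

The bits $\mathbf A_S$ then appear unchanged in the data of $\mathbf X$. Given $\boldsymbol\sigma$, these data can be written with $N-\#\{i:v_{i,0}\ne0\}$ bits, including the bits $\mathbf A_S$. Hence

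$$H(\mathbf X\mid K,\boldsymbol\sigma)\le Nf(a_0,0)+N-\eta n-a_0N .$$

By (8) and the trivial bound $f(a_0,0)\le a_0$, we get $f(a_0,0)\to a_0$.

Corollary 5 and part 1 of Lemma 8 now give

$$H(\mathbf B\mid K,\mathbf X,\mathbf Z)\ge2\xi n-o(n).$$

This contradicts (10), and Theorem 1 is proved. ∎

## 6. Consequences

**Proof of Corollary 2.** Adding constant sources extends Theorem 1 to every $m\ge3$. Part 2 follows because the non-halting machines are not recursively enumerable.

For part 1 with $m\ge3$, note that $U(p)$ is closed. An algorithm for the distance would therefore let us enumerate the pairs with $u\notin U(p)$, contradicting part 2. For $m\le2$, Theorem 1 and Remark 1 of [1] express $U(p)$ as the convex hull of a computable compact set, plus a fixed ray. The distance to such a set is computable.

For part 3, suppose that a finite-letter characterization exists. Replace each inequality by the amount by which it is violated, "and" by maximum, and "or" by minimum. This gives a nonnegative function on a product of simplices that is computable and has a computable modulus of continuity. Its minimum is positive exactly when $u\notin U(p)$. Grid search approximates the minimum to any accuracy, again contradicting part 2. ∎

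**Proof of Theorem 3.** Take $L=0$, so that $N=nd$. Let $W=(A,B)$ be uniform in $\mathbb F_2^{2d}$, and put

$$Y_1=A,\qquad Y_2=B,\qquad Y_3=(v,w,Q_vA,Q_wB),$$

where $v\in\mathcal V$ and $w\in\mathcal W$ are uniform and independent of each other and of $W$. Let $Z$ be $W$ with each bit erased independently with probability $1/2$. Take $(R_0,R_1)=(d,11d/4)$.

Suppose that $M$ halts. Take a wiring with no obstruction, and send $K=\mathbf A+\Pi\mathbf B$ on each successive group of $n$ letters. Decoders 1 and 2 recover $\mathbf W$. So does decoder 3, since the difference of two distinct candidates would be an obstruction. Finally, $H(\mathbf Z\mid K)=2N+3N/4$, so Slepian–Wolf coding over the groups serves decoder 4 at rate $11d/4$.

Conversely, suppose that the pair is achievable. The rate bounds and Fano's inequality give

$$H(\mathbf A\mid K),\ H(\mathbf B\mid K)\ge N-o(n),\qquad H(\mathbf Z\mid K)\le\tfrac{11}4N+o(n),\qquad H(\mathbf W\mid K,\mathbf Y_3)=o(n). \tag{12}$$

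The noise is independent of $(K,\mathbf W)$, because encoder 0 sees only $\mathbf W$. So Theorem 4 applies with $a_0=1$ and $\alpha=1/2$.

For the linear channel $W\mapsto Y_3$, an obstruction with at most $k\mu$ wires lies in the kernel with probability at least $4^{-dk\mu}$. If $M$ did not halt, Lemma 7 and Corollary 5 would give

$$H(\mathbf B\mid K,\mathbf Y_3)\ge4^{-dk\mu}\lambda n/\mu^2-o(n),$$

contradicting (12). ∎

**The entropy characterization problem.** For the same source, the problem of [4, Ch. 15] asks for the closure of the set of vectors

$$\tfrac1n\big(H(\mathbf W\mid K),\,H(\mathbf Y_1\mid K),\,H(\mathbf Y_2\mid K),\,H(\mathbf Y_3\mid K),\,H(\mathbf Z\mid K)\big),$$

over functions $K$ of $\mathbf W$. If $M$ halts, the code above attains

$$\big(d,\ d,\ d,\ d+\log(|\mathcal V||\mathcal W|),\ 11d/4\big).$$

Conversely, convergence to this point implies (12), because

$$H(\mathbf W\mid K,\mathbf Y_3)=H(\mathbf W\mid K)+H(\mathbf Y_3\mid\mathbf W)-H(\mathbf Y_3\mid K).$$

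So the point lies in the region exactly when $M$ halts. The entropy characterization problem therefore has no computable solution for four channels.
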